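\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\ep}{\epsilon}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\se}{\mathsf e}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\PP}{\mathbb P}

\title{Adiabatic limits of Hermitian Yang--Mills connections and parabolic sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

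\begin{document}

\begin{abstract}
Let $f:Y\to X$ be a fibration of compact Kähler manifolds, with arbitrary singular fibres, and let $E$ be a vector bundle on $Y$ which is trivial on the general fibre. We prove that, as the fibres shrink, the Hermitian Yang--Mills connections on $E$ converge to the Hermitian Yang--Mills connection of a polystable parabolic sheaf on $X$, and we determine this sheaf. Its parabolic structure is the barycentre of the lattices defined by $E$ along the components of the singular fibres, provided that this barycentre is semistable. Otherwise it solves a global variational problem and the limit is reducible. Every stable parabolic sheaf occurs as a limit.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{}
Let $f:Y\to X$ be a surjective holomorphic map between compact connected Kähler manifolds, with connected fibres of positive dimension, and consider the Kähler forms
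$$\omega_\ep=f^*\omega_X+\ep\,\omega_Y.$$
The singular fibres may be reducible, non-reduced or of excess dimension, and the discriminant may have any singularities. Let $E\to Y$ be a holomorphic vector bundle which is trivial on the general fibre and $\omega_\ep$-polystable for a sequence $\ep\to0$. By \cite{Do1,UY} it carries Hermite--Einstein metrics $h_\ep$.

We prove that the Chern connections of the $h_\ep$ converge away from the discriminant, without passing to a subsequence. The limit is the pullback of the Hermitian Yang--Mills connection of a polystable parabolic sheaf on $X$, which we compute from $E$ (see Theorem \ref{main}).

The answer is as follows. Off the discriminant we have $E=f^*V$. Along each component of the preimage of a prime divisor of $X$, the bundle $E$ defines a lattice in $f^*V$, that is, a point in a Bruhat--Tits building. We weight these points by the volumes of the components and take their barycentre, which is a parabolic structure on $V$. If it is semistable, the limit is given by its Jordan--H\"older factors.

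However, the barycentre can be unstable even though $E$ is stable. In general the correct parabolic structure is a critical point of the mean square distance to the lattices minus a multiple of the square norm of the Harder--Narasimhan type. The limit is then a direct sum, whose summands are shifted along the discriminant until their slopes agree. In particular, \emph{the limiting holonomy around a singular fibre is not determined by the germ of $E$ along that fibre} (see Subsection \ref{curve}).

Conversely, the Hermite--Einstein metric of any stable parabolic sheaf, along any divisor, is a limit of Hermite--Einstein metrics of ordinary stable bundles (see Corollary \ref{every}).

\subsection{}
Our starting point is the work of Mundet i Riera \cite{M}. He realised parabolic bundles on $X$ as equivariant bundles on towers of conic bundles over $X$, and he compared the two stability conditions for small fibres. That comparison is numerical, and it concerns special fibrations and bundles with restricted weights. In \cite[\S4]{M} he asks how to understand the remaining equivariant bundles in terms of $X$. Theorem \ref{main} describes the limit of the connections themselves, for any fibration and with no symmetry. The phenomenon above already occurs for the bundles excluded in \cite{M}. Other descriptions of parabolic bundles by ordinary or equivariant ones appear in \cite{Bi,GS}.

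The closest analytic result is that of Sektnan and Tipler \cite{ST}. They treat a submersion and a pullback bundle, and in the semistable case they impose three conditions on the Jordan--H\"older filtration. Our theorem identifies the limit without any of these hypotheses, although in a weaker topology than theirs. Lam \cite{La} constructs solutions on products from solutions of a family Hermite--Einstein equation. Limits of instantons on collapsing four-manifolds are studied in \cite{DS,Fu,DJ,DJZ}. Parabolic weights selected by a global condition were found by Mochizuki \cite{Mo} for rank two Higgs bundles with large Higgs field.

Triviality on the general fibre is essential to our proof, and we make no claim without it. If the fibres are rational curves, however, any bundle which is polystable for small $\ep$ is projectively trivial on the general fibre, so the theorem applies to its endomorphism bundle.

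\subsection{}
We do not solve any model problem near the singular fibres. We construct a reference metric $h^0$ which is almost Hermite--Einstein away from them, and whose remaining curvature concentrates at distance about $\sqrt\ep$ from the discriminant. A priori, the eigenvalues of $\log((h^0)^{-1}h_\ep)$ can then have Dirichlet energy of order $\log(1/\ep)$.

The main step improves this to an arbitrarily small multiple of $\log(1/\ep)$. We restrict Donaldson's functional to discs transverse to the singular fibres and average over rotations. This reduces the estimate to the positivity of a sum of Busemann functions, as in \cite{KLM}. Different discs are compared using Cao's bound \cite{Ca} for the first eigenvalue of a degenerating fibre. A logarithmic cutoff then removes the singular fibres from Bochner's formula.

\subsection{}
Section \ref{herm} recalls some facts on Hermitian metrics, and Section \ref{par} treats metrics on parabolic sheaves. In Section \ref{bal} we state the main theorem and solve the variational problem. The reference metrics are built in Section \ref{ref}, and the energy estimate is proved in Section \ref{energy}. Section \ref{proof} completes the proof, and Section \ref{ex} gives examples.

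\subsection{Notations and conventions}
We put $m=\dim X\geq1$ and $m+d=\dim Y$, and we omit $f^*$ before forms and functions. Both $X$ and the smooth fibres $Y_x$ have volume $1$. We use $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and $\Theta(h)=\frac{i}{2\pi}F_h$. Set
$$\Omega_v=\omega_X^m\wedge\omega_Y^{d-1},\qquad \Omega_h=\omega_X^{m-1}\wedge\omega_Y^d,\qquad \Omega_\ep=\frac{d}{m\ep}\Omega_v+\Omega_h+O(\ep),$$
where $\Omega_\ep$ is the appropriate multiple of $\omega_\ep^{m+d-1}$; the last term is semipositive. Let $r=\rk E$ and $\mu=c_1(E)\cdot\Omega_h/r$. The Hermite--Einstein equation is
$$K(h):=\Theta(h)\wedge\Omega_\ep-\mu_\ep\,dV_\ep=0,$$
where $dV_\ep$ has mass $1$ and $\mu_\ep=\mu+O(\ep)$. On $X$ we write $K(k)=\Theta(k)\wedge\omega_X^{m-1}-\mu\,\omega_X^m$. Throughout, $L=\log(1/\ep)$.

A \emph{general} point of a divisor is one outside a closed set which is locally contained in proper analytic subsets. Filtrations $\xi$ are decreasing and indexed by $\mathbb R$. We put $|\xi|^2=\sum a^2\dim\gr^a_\xi$ and, for a subspace $S$, $\wt_\xi(S)=\sum a\dim\gr^a_\xi S$.

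\section{Hermitian metrics}\label{herm}

\subsection{Donaldson's functional}
Let $s$ be an $h$-Hermitian endomorphism with eigenvalues $\lambda_1\geq\dots\geq\lambda_r$, and put $x_{ab}=\lambda_a-\lambda_b$. Let $\alpha_{ab}$ be the entries of $\bar\partial s$ in an orthonormal eigenbasis. Set $\beta_{ab}=\frac i{2\pi}x_{ab}^{-2}\,\bar\alpha_{ab}\wedge\alpha_{ab}$, or $\beta_{ab}=0$ if $x_{ab}=0$. The semipositive forms
$$\fd(s)=\sum_a d\lambda_a\wedge d^c\lambda_a,\qquad \fe(s)=\tfrac12\fd(s)+\sum_{a,b}(e^{x_{ab}}-1-x_{ab})\beta_{ab}$$
are defined almost everywhere. If $s$ is multiplied by a function $0\leq\theta\leq1$, the last sum is multiplied by at most $\theta$.

For a closed form $\Omega$ and compactly supported $s$, Donaldson's functional is
$$M(h,he^s)=\int\big(\tr(s\Theta(h))+\fe(s)\big)\wedge\Omega.$$
It satisfies $M(h,h'')=M(h,h')+M(h',h'')$ (see \cite{Do1,Si}). For a smooth symmetric function $\Phi$ on $\mathbb R^r$, differentiating $d^c\Phi(\lambda)$ gives Bochner's formula
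\begin{gather}
dd^c\Phi(\lambda)=Q_\Phi+\tr\big(\Phi'(s)(\Theta(h)-\Theta(he^s))\big),\label{bochner}\\
Q_\Phi=\sum\Phi_{ab}\,d\lambda_a\wedge d^c\lambda_b+\sum(\Phi_a-\Phi_b)(e^{x_{ab}}-1)\beta_{ab}.\notag
\end{gather}
Here $Q_\Phi\geq0$ if $\Phi$ is convex, and $Q_\Phi\geq\fe(s)$ if $\Phi=\frac12|\lambda|^2$.

\subsection{Negativity}\label{neg}
Let $\Xi\geq0$ be a $(1,1)$-form. A possibly degenerate metric $h$ is \emph{$\Xi$-negative} if $dd^c\log h(v,v)\geq-\Xi$ for all local holomorphic sections $v$. If $h=\sum h_\alpha$ and each $h_\alpha$ is $\Xi_\alpha$-negative, then
$$dd^c\log h(v,v)\geq-\sum\Xi_\alpha\,h_\alpha(v,v)/h(v,v).$$
A smooth $\Xi$-negative metric satisfies $\Theta(h)\leq\Xi$ in the sense of Griffiths, and hence
\begin{equation}\label{twosided}
\pm\Theta(h)\leq(r+1)\Xi-\tr\Theta(h).
\end{equation}

\subsection{The symmetric space}\label{sym}
Let $\cH$ be the space of Hermitian products on $\mathbb C^r$, with base point $1$ and metric $\tr(h^{-1}\dot h)^2$. It has nonpositive curvature. The barycentre $\bar h$ of a compactly supported probability measure is characterised by $\int\log(\bar h^{-1}h)=0$. The distance between the barycentres of two families is at most the mean distance between their members.

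A filtration $\xi$ splits orthogonally and so defines a Hermitian operator and a ray $e^{-\ell\xi}$. Its Busemann function is
$$b_\xi(h)=\sum a\log\det(h|\gr^a_\xi),\qquad b_\xi(1)=0.$$
It is convex, $|\nabla b_\xi|=|\xi|$, and the ray is a gradient line of $-b_\xi$. If $\xi'$ has least weight $a_0$, the slope at infinity of $b_\xi$ along $e^{-\ell\xi'}$ is (see \cite{KLM})
\begin{equation}\label{slope}
-a_0\wt_\xi(\mathbb C^r)-\int_{a_0}^\infty\wt_\xi(\xi'^a)\,da.
\end{equation}

\section{Parabolic sheaves}\label{par}

\subsection{Definitions}
Let $D=\sum D_i$ be a reduced divisor on $X$, possibly empty. Put $\delta_i=\int_{D_i}\omega_X^{m-1}$ and $\delta=\sum\delta_i$. A \emph{parabolic structure} $P$ on a reflexive sheaf $V$ consists of a decreasing left continuous family of reflexive subsheaves $P_i^a\subset V(*D_i)$, $a\in\mathbb R$, for each $i$. These agree with $V$ off $D_i$, have finitely many jumps in $[0,1)$, and satisfy $P_i^{a+1}=P_i^a(-D_i)$. Sections of $P_i^a$ have \emph{order} at least $a$. The usual convention is the case $P^0_i=V$.

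The order is a non-archimedean norm. Two norms, or a norm and a flag, have a common orthogonal basis \cite{BT}. So near a general point of $D_i=\{t=0\}$ there are \emph{adapted} frames $v_j$, with orders $p_j$, such that the $t^{\lceil a-p_j\rceil}v_j$ generate $P_i^a$. Subsheaves, quotients and duals inherit parabolic structures. If $p_i(V)$ is the order of a generator of $\det V$, we set
$$\deg_PV=\deg V+\sum\delta_ip_i(V).$$
Slopes and stability are defined with this degree.

\subsection{Adapted metrics}\label{adapted}
Let $Z\subset X$ be an analytic set of codimension at least $2$, which we enlarge when necessary, and let $X^\circ=X\setminus(D\cup Z)$. Let $\sigma=\prod\sigma_i$ be the canonical section of $\cO(D)$, with $|\sigma|\leq1$. Choose $\tau\leq|\sigma|$, smooth on $X^\circ$, such that $\log\tau$ is quasi-plurisubharmonic with analytic singularities exactly along $D\cup Z$.

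Let $\zeta_\ep$ be a fixed cutoff function of $L^{-1}\log\tau$, equal to $1$ where $\tau\geq\ep^{1/8}$ and to $0$ where $\tau\leq\ep^{1/4}$. The closed positive forms $\Sigma_\ep=C\,dd^c(L\tau^{1/L})+C^2\omega_X$ lie in a fixed class and satisfy, for large $C$,
\begin{equation}\label{cut}
\pm L\,dd^c\zeta_\ep\leq\Sigma_\ep,\qquad L\,d\zeta_\ep\wedge d^c\zeta_\ep\leq\Sigma_\ep.
\end{equation}

\begin{lemma}\label{cutoff}
Let $u_\ep$ be functions on the support of $\zeta_\ep$ which are $O(L)$, and uniformly bounded near each general point of $D$. Then $\int u_\ep\,dd^c\zeta_\ep\wedge\omega_X^{m-1}\to0$.
\end{lemma}
\begin{proof}
Use (\ref{cut}). A limit of the $\Sigma_\ep$ is a closed positive $(1,1)$-current, so it does not charge $Z$ or the non-general points of $D$.
\end{proof}

Take a coherent subsheaf $\cW\subset V^*$ which agrees with $V^*$ on $X^\circ$. For each jump $a\in[0,1)$ of the dual structure, and for $a=0$, let $\phi_{a\alpha\beta}$ be local generators of the sheaf of sections of $\cW(*D)$ of order at least $a$ along every $D_i$. With a partition of unity $\vartheta_\alpha^2$, put
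$$k(v,v)=\sum|\sigma|^{-2a}\vartheta_\alpha^2|\phi_{a\alpha\beta}(v)|^2.$$
Such metrics, and their restrictions to saturated subsheaves, are called \emph{model metrics}. They are $C\omega_X$-negative on $X^\circ$, by Demailly's gluing lemma \cite[Lemma 3.5]{De2}. Near general points of $D$ they are uniformly equivalent to $\diag(|t|^{2p_j})$. By \L ojasiewicz's inequality, any two differ by factors bounded by powers of $\tau$. A metric on $X^\circ$ is \emph{adapted} if it has these last two properties.

For a model metric $k$ and a smooth metric $k_0$ on $\det V$, let
$$\psi=\log(\det k/k_0)-\sum p_i(V)\log|\sigma_i|^2.$$
This function is quasi-plurisubharmonic on $X^\circ$ and bounded near general points of $D$, so it extends to a quasi-plurisubharmonic function on $X$. By (\ref{twosided}), $\pm\Theta(k)\leq T:=dd^c\psi+C\omega_X$. Since $\psi$ is locally bounded outside codimension $2$, we have $\int|\psi|\,T\wedge\omega_X^{m-1}<\infty$ by \cite[III.4.5]{De1}. In particular $\nabla\psi\in L^2$.

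Lemma \ref{cutoff} gives the Chern--Weil formula $\deg_PS=\int_{X^\circ}\tr\Theta(k|_S)\wedge\omega_X^{m-1}$ for every saturated subsheaf $S$. Moreover, $C[\omega_X]-c_1(S)$ is pseudoeffective, with $C$ independent of $S$. As $c_1(S)$ is integral, we obtain:
\begin{equation}\label{finite}
\text{the degrees of saturated subsheaves take finitely many values above any bound.}
\end{equation}

\subsection{Hermite--Einstein metrics}
For normal crossing divisors, the existence statement below is the parabolic Hitchin--Kobayashi correspondence (compare \cite{Li,JL}). We need arbitrary divisors and an approximation property, so we give a proof, following Simpson's method \cite{Si}.

\begin{proposition}\label{HE}
Let $G$ be a stable parabolic sheaf of slope $\mu$, with model metric $k$. There is an adapted metric $k_\infty$ with $K(k_\infty)=0$. Its connection is irreducible and is the same for all adapted solutions.

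There are also smooth metrics $k^{(l)}$, each equal to $k$ outside a compact subset of $X^\circ$, such that $\|K(k^{(l)})\|_{L^1}\to0$ and constant multiples of $k^{(l)}$ converge to $k_\infty$ in $C^\infty_{\rm loc}$.
\end{proposition}
\begin{proof}
Put $K=K(k)$ and assume $\psi\leq-1$. Exhaust $X^\circ$ by smooth domains $X_l$, and solve $K(ke^{s_l})=0$ on $X_l$ with $s_l=0$ on the boundary \cite{Do2}. Let $u_l$ be the trace-free part of $s_l$. By (\ref{bochner}), $dd^c|u_l|\wedge\omega_X^{m-1}\geq-|K|$. So the functions $\max(|u_l|+C\psi,0)$, extended by zero, are uniformly quasi-subharmonic on $X$, and
\begin{equation}\label{dom}
|u_l|\leq C(1+\|u_l\|_{L^1}+|\psi|).
\end{equation}
Also $\int Q_\Phi\wedge\omega_X^{m-1}=-\int\tr(u_lK)$, where $\Phi$ is half the square norm of the trace-free part.

Suppose that $\|u_l\|_{L^1}\to\infty$. The right hand side of (\ref{dom}) is integrable against $|K|$, so the argument of \cite[Lemmas 5.4--5.7]{Si} applies to $u_l/\|u_l\|_{L^1}$. With the regularity theorem of \cite{UY}, it yields a proper saturated subsheaf $S\subset G|_{X^\circ}$ with square integrable second fundamental form and Chern--Weil slope at least $\mu$.

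We claim that $S$ extends to $X$. On almost every punctured disc transverse to $D$, the line bundle $\det S$ has curvature of finite mass, bounded above. It therefore has a generator whose norm is bounded by a power of $|t|$, and such a generator is meromorphic at $t=0$. By Levi's extension theorem, the Pl\"ucker coordinates of $S$ are meromorphic at general points of $D$, and hence everywhere. The extension contradicts stability.

Thus the $u_l$ are locally bounded and $\int\fd(u_l)\wedge\omega_X^{m-1}\leq C$. As for the trace, the equation $dd^cw\wedge\omega_X^{m-1}=\tr K$ has a solution $w$ with $w+\psi$ smooth on $X$. The function $\tr s_l$ is the orthogonal projection of $w$ onto $H^1_0(X_l)$, so it has bounded energy. Harmonic functions of finite energy on $X^\circ$ are constant, by (\ref{cut}). Hence $\tr s_l\to w$ up to constants. Interior estimates now give a subsequence converging, up to scale, to a solution $k_\infty$. It is adapted by (\ref{dom}).

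Integrating $dd^c|s_l|\wedge\omega_X^{m-1}\geq-|K|$ against $1-\zeta_\ep$ gives, for large $l$,
$$\int_{\partial X_l}|\nabla s_l|\leq C\int(1-\zeta_\ep)|K|+C\|\nabla\zeta_\ep\|_{L^2}\|\nabla|s_l|\|_{L^2}.$$
So the left hand side tends to $0$. Cutting off $s_l$ in a thin collar of $\partial X_l$ produces $k^{(l)}$.

If $k_\infty e^s$ is another adapted solution, apply (\ref{bochner}) and Lemma \ref{cutoff} to $\Phi=\sum(1+\lambda_a^2)^{1/2}$. We get $Q_\Phi=0$, so $s$ is parallel. Finally, a parallel orthogonal projection is holomorphic and bounded, hence meromorphic along $D$. Its image has slope $\mu$ by Lemma \ref{cutoff}, so it is $0$ or $G$.
\end{proof}

\section{Balanced pairs}\label{bal}

\subsection{The filtrations defined by $E$}\label{filt}
Let $V=(f_*E^*)^*$. Choose $D$ and $Z$ so that over $X^\circ$ the map $f$ is a submersion and $E=f^*V$, and put $Y^\circ=f^{-1}(X^\circ)$. The letter $\Gamma$ will denote the components of $f^*D$ which dominate some $D_i$, and $n=n_\Gamma$ their multiplicities. Put $\delta_\Gamma=n_\Gamma\int_\Gamma\Omega_h$, so that $\sum\delta_\Gamma=\delta$. For general $x\in D$,
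$$\nu_x=\sum_\Gamma n_\Gamma\,\omega_Y^d|_{\Gamma\cap Y_x}$$
is a probability measure on $Y_x$.

Fix a parabolic structure $P$ and a general point $x\in D_i$. The space $H_x=\bigoplus_{a\in[0,1)}(\gr^aP_i)_x$ is graded by $\mathbb R/\mathbb Z$. We identify it with the span of the multivalued frame $\hat v_j=t^{-p_j}v_j$.

Near a general point $y\in\Gamma$ over $x$ there are coordinates in which $f(z,x',w)=(z^n,x')$. There is also a holomorphic frame $\se_a$ of $E$ which is adapted to $f^*P$, with orders $q_a$; here $z$ has order $1/n$. The matrix expressing the $t^{-q_a}\se_a$ in terms of the $\hat v_j$ is an invertible matrix plus $O(|t|^\varsigma)$, for some $\varsigma>0$. So these vectors converge, as $z\to0$, to a basis of $H_x$.

Let $\xi_y$ be the filtration of $H_x$ which gives weight $-q_a$ to the $a$-th basis vector. Changing the branch of $z$ rescales the graded pieces, so $\wt_{\xi_y}(S)$ is well defined for graded subspaces $S$. The number $|\xi_\Gamma|:=|\xi_y|$ is the distance between $f^*P$ and the lattice $E$ in the building.

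A filtration $F$ of $V$ by saturated subsheaves also induces a filtration of $H_x$, which we again call $F$.

\begin{definition}
The pair $(P,F)$ is \emph{balanced} if:

(a) each nonzero $\gr^c_FV$ is $P$-semistable of slope $\mu+c\delta$;

(b) for almost every $x\in D$ and every graded subspace $S\subset H_x$,
$$W_x(S):=\int\wt_{\xi_y}(S)\,d\nu_x(y)+\wt_F(S)\leq0,$$
with equality for $S=H_x$.
\end{definition}

If $\delta>0$, condition (a) says that $F$ is the rescaled Harder--Narasimhan filtration of $P$.

\subsection{The limit theorem}
Given a balanced pair, refine $F$ by Jordan--H\"older filtrations to
$$0=V_0\subset V_1\subset\dots\subset V_N=V,$$
with weights $c_1\geq\dots\geq c_N$. Let $G_j=(V_j/V_{j-1})^{**}$, with all orders lowered by $c_j$. Each $G_j$ is a stable parabolic sheaf of slope $\mu$. Let $k_\infty$ be the metric on $G=\bigoplus G_j$ given by Proposition \ref{HE}. We enlarge $Z$ so that the $V_j$ are subbundles on $X^\circ$.

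\begin{theorem}\label{main}
Suppose that $E$ is trivial on the general fibre and has an $\omega_\ep$-Hermite--Einstein metric $h_\ep$ for each $\ep$ in a sequence tending to $0$. Then:

(1) There exists a balanced pair.

(2) For any balanced pair there are smooth isometries $f^*(G,k_\infty)\to(E,h_\ep)$ over $Y^\circ$, under which the Chern connections of $h_\ep$ converge in $L^1_{\rm loc}(Y^\circ)$ to the Chern connection of $f^*k_\infty$.

(3) If $N=1$, constant multiples of $h_\ep$ converge to $f^*k_\infty$ locally uniformly on $Y^\circ$.
\end{theorem}

Limits in $L^1_{\rm loc}$ are unique up to gauge, because the gauge transformations comparing two of them are bounded in $W^{1,1}_{\rm loc}$. So the limit connection does not depend on the balanced pair. We prove (1) now, and (2) and (3) in Section \ref{proof}.

\subsection{Degrees}
For a saturated $S\subset V$, let $S_E\subset E$ be the saturated subsheaf which agrees with $f^*S$ on $Y^\circ$. Put $\deg_ES=c_1(S_E)\cdot\Omega_h$. Let $q_\Gamma(S)$ be the order along $\Gamma$ of a generator of $\det S_E$. Divisors lying over a set of codimension $2$ have zero $\Omega_h$-degree, so
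\begin{equation}\label{degE}
\deg_ES=\deg_PS-\sum\delta_\Gamma\,q_\Gamma(S).
\end{equation}
In particular, (\ref{finite}) also holds for $\deg_E$.

\begin{lemma}\label{stab}
If $E$ is $\omega_\ep$-semistable for a sequence $\ep\to0$, then
\begin{equation}\label{limss}
\deg_ES\leq\mu\rk S\quad\text{for all saturated }S\subset V.
\end{equation}
If the inequality is strict for all $S\neq0,V$, then $E$ is $\omega_\ep$-stable for all small $\ep$.
\end{lemma}
\begin{proof}
The first claim holds because $c_1(S_E)\cdot\Omega_v=0$. For the second, let $S'\subset E$ be saturated. The class $C[\omega_Y]-c_1(S')$ is pseudoeffective, so
$$c_1(S')\cdot\Omega_\ep\leq\tfrac d{m\ep}c_1(S')\cdot\Omega_v+c_1(S')\cdot\Omega_h+C\ep,\qquad c_1(S')\cdot\Omega_h\leq C.$$
By semicontinuity, $(\det S')^*$ has a section on a fixed smooth fibre. Thus $c_1(S')\cdot\Omega_v$ is either at most a fixed negative number, or zero. In the latter case $S'=S_E$ for some $S$, and (\ref{finite}) gives a uniform gap in (\ref{limss}).
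\end{proof}

\subsection{Proof of (1) in Theorem \ref{main}}\label{exist}
We use only (\ref{limss}) and the lattices of $E$ along the $\Gamma$, and we argue by induction on the rank.

Suppose first that (\ref{limss}) is strict for $S\neq 0,V$. Define
$$\cE(P,F)=\frac12\sum\delta_\Gamma|\xi_\Gamma|^2-\sum_cc\,(\deg_P-\mu\rk)(\gr^c_FV)+\frac\delta2|F|^2.$$
By (\ref{degE}), adding one constant to all orders and all weights does not change $\cE$. So we may assume that the least weight of $F$ is $0$.

The number $q_\Gamma(S)$ lies between the sums of the $\rk S$ smallest and the $\rk S$ largest $q_a$. Hence $|\sum c\,q_\Gamma(\gr^c_FV)|\leq|F||\xi_\Gamma|$, and
$$\cE\geq\frac12\sum\delta_\Gamma(|\xi_\Gamma|-|F|)^2+\int_0^\infty(\mu\rk F^c-\deg_EF^c)\,dc.$$
By (\ref{finite}) the integral is at least $|F|/C$. So $|F|$ and the $|\xi_\Gamma|$ are bounded along a minimising sequence.

We may also assume that the $\deg F^c$ are bounded below, since otherwise closing the corresponding gap between weights decreases $\cE$. Now a pair consists of chains of lattices, a flag of subsheaves, and real weights. For fixed chains and flag, $\cE$ is a continuous piecewise quadratic function of the weights. Within our bounds only finitely many such functions occur, by (\ref{finite}). Therefore $\cE$ has a minimum $(P,F)$.

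Raising the weight of a subsheaf of $\gr^c_FV$, and raising or lowering that of the whole of $\gr^c_FV$, gives (a).

Next let $S$ be a graded subsheaf of $\bigoplus\gr^aP_i$, and raise the orders on $S$ by a small $\theta>0$. The chains of lattices do not depend on $\theta$, so one adapted frame serves for all small $\theta\geq0$. Computing in such frames, the derivative of $\cE$ at $\theta=0$ is $-\delta_iW_x(S)$ for general $x$. Thus $W_x(S)\leq0$, with equality for the whole sheaf.

It remains to pass from subsheaves to subspaces. The function $W_x$ is supermodular, so it has a unique largest maximiser $S_x$. The $\xi_y$ are given by coherent subsheaves on the compact spaces $\Gamma$, so $W$ is constructible on the relative Grassmannian over $D_i$. Hence $x\mapsto S_x$ is meromorphic and comes from a subsheaf. This proves (b).

Suppose now that equality holds in (\ref{limss}) for some $S\neq 0,V$. By induction, $S$ and $V/S$ have balanced pairs $(P',F')$ and $(P'',F'')$, for the lattices $S_E$ and $E/S_E$. Add a large constant $a$ to the orders of $P'$ and to the weights of $F'$. Take the direct sum with $(P'',F'')$, using local meromorphic splittings.

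For large $a$ the result does not depend on the splittings, so it is globally defined. Moreover, $\xi_y$ is then the direct sum of $\xi_y'$, with weights lowered by $a$, and $\xi''_y$. Conditions (a) and (b) follow. \qed

\medskip
A minimiser $P_0$ of $\cE(\cdot,0)$ is the \emph{barycentre} of the lattices. It satisfies (b) with $F=0$, and it has slope $\mu$ by (\ref{degE}). So $(P_0,0)$ is balanced whenever $P_0$ is semistable.

\section{The reference metrics}\label{ref}

Fix a balanced pair and a small $\eta>0$. From now on, constants $C$ are independent of $\ep$ and $\eta$, while constants $C'$ may depend on $\eta$. The symbol $o(\cdot)$ refers to $\ep\to0$ with the other parameters fixed.

\subsection{Boxes and leaves}
Choose finitely many disjoint charts $(t,x')$ at general points of $D$, with frames $v_j$ adapted to $P$ and to the flag $(V_j)$. We take them small, with $\partial_t$ almost orthogonal to $D$, so that
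\begin{equation}\label{chart}
\omega_X^{m-1}\geq(1-\eta)\,\omega_D^{m-1}.
\end{equation}
Here $\omega_D$ is the pullback of $\omega_X|_D$ by $(t,x')\mapsto x'$.

Over these charts choose finitely many disjoint boxes $U_\alpha$, with coordinates $(z,x',w)$ and frames $\se_a$ as in Subsection \ref{filt}. Let $dy$ be the measure $\Omega_h|_\Gamma$. We can arrange that some open set $\Gamma'\Subset\bigcup U_\alpha\cap\{z=0\}$ contains all of $\bigcup\Gamma$ except a set of measure at most $\eta$. The discs $(x',w)=\text{const}$ through points of $\Gamma'$ are called \emph{leaves}. Fix cutoffs $\vartheta_\alpha$, supported in $U_\alpha$ and equal to $1$ near the closure of $\Gamma'\cap U_\alpha$.

\subsection{The metrics}
Take a model metric $k_j$ on $V/V_{j-1}$, choosing for $\cW$ the annihilator of $V_{j-1}$ in $f_*E^*$. Modify it on a compact subset of $X^\circ$ so that $|\sigma|^{-2c_j}k_j|_{G_j}$ is one of the metrics $k^{(l)}$ of Proposition \ref{HE}, with $l\geq1/\eta$ and $\|K\|_{L^1}\leq\eta$.

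Let $\varrho=\sqrt\ep/L$. Let $\rho$ be a regularised maximum of $|\sigma|$ and $\varrho$, equal to $|\sigma|$ where $|\sigma|\geq2\varrho$, and with $dd^c\log\rho\geq-C\omega_X$. Let $g$ be a fixed metric on $E$, and let $g_\alpha=\diag(\varrho^{2q_a})$ in the frame $\se_a$ on $U_\alpha$. For large constants $B\gg A\gg0$, define
\begin{align*}
k^\ep&=\sum_jL^j(\varrho/\rho)^{2c_j}k_j,\\
h^0&=(|\sigma|/\rho)^{2A}f^*k^\ep+\ep^Bg+(\varrho/\rho)^{2A}\sum_\alpha\big(\ep^{2B(1-\vartheta_\alpha)}-\ep^{2B}\big)g_\alpha.
\end{align*}
This is a $C^4$ metric on $E$ over the whole of $Y$, smooth over $Y^\circ$.

On a leaf through $y$, put $\ell=\log(|t|^2/\varrho^2)$. Consider the broken geodesic in $\cH$ given by
$$\gamma^0_y(\ell)=e^{-\ell F}\quad(\ell\geq0),\qquad \gamma^0_y(\ell)=e^{-|\ell|\xi_y}\quad(\ell\leq0).$$
Fix $\kappa>0$, small in terms of the weights, the multiplicities and $\varsigma$.

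\begin{lemma}\label{reference}
(1) Outside a compact subset of $Y^\circ$ we have $\pm\Theta(h^0)\leq T_\ep$, where $T_\ep$ differs by $o(1)$ in $L^1$ from a closed form whose class is independent of $\ep$ and $\eta$.

(2) $\|\Theta(h^0)\wedge\Omega_v\|_{L^1}=o(\ep)$.

(3) $\int\zeta_\ep|K(h^0)|\leq C\eta+o(1)$. After suitable isometries, the connection of $h^0$ converges smoothly on compact subsets of $Y^\circ$ to the pullback of the connection of $\bigoplus|\sigma|^{-2c_j}k_j|_{G_j}$.

(4) On the annulus $|\ell|\leq4\kappa L$ of a leaf, the matrix of $h^0$ in the frame $\hat v_j$ is at distance $O(\log L)$ from $\gamma^0_y(\ell)$. On the part $\tau\leq\ep^{1/8}$ of a leaf, $\Theta(h^0)$ has bounded mass, and its mass outside $|\ell|\leq\kappa L$ is $o(1)$. This is uniform in $y\in\Gamma'$.
\end{lemma}
\begin{proof}
(1) We may ignore the modifications of the $k_j$. The terms with coefficient $-\ep^{2B}$ are negligible in $C^2$ next to $\ep^Bg$, and we absorb them into it. Put $\Xi_\ep=C(dd^c\log\rho+C\omega_Y)$. The first two summands of $h^0$ are $\Xi_\ep$-negative, and the box terms are $(\Xi_\ep+C'L\omega_Y)$-negative.

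Let $\varpi_1$ and $\varpi_2$ be the largest fractions of $h^0$ contributed on a fibre by the box terms and by $\ep^Bg$. For large $A$ we have $\varpi_1\leq C'(\varrho/\rho)^4$. As the boxes lie over smooth points of $D$, it follows that $\int_X\varpi_1\leq C'\varrho^2$.

By \L ojasiewicz's inequality, in frames of $E$ the $f^*k_j$, their inverses and their derivatives are bounded by powers of $\tau$. So $\varpi_2\leq\min(1,\ep^{B-C}\tau^{-C})$, with $C$ independent of $B$, and $\int_X\varpi_2\leq\ep^2$ for large $B$. By Subsection \ref{neg}, $h^0$ is $(\Xi_\ep+C'L\varpi_1\omega_Y)$-negative. Now apply (\ref{twosided}).

(2) The first summand of $h^0$ is flat on the fibres. So on a smooth fibre $h^0$ is $C'L(\varpi_1+\varpi_2)\omega_Y$-negative. Since $E$ has degree zero there, (\ref{twosided}) bounds the norm in question by $C'L\varrho^2=o(\ep)$.

(3) On the support of $\zeta_\ep$ we have $\rho=|\sigma|$. There $h^0$ agrees with $f^*k^\ep$ up to a relative error $O(\ep^2)$ in $C^2$, for large $A$ and $B$; on compact subsets of $Y^\circ$ the same holds in every $C^p$. So it suffices to study $k^\ep$ on $X$.

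Split the flag smoothly and rescale $G_j$ by the constant $(L^j\varrho^{2c_j})^{-1/2}$. The ratios of consecutive constants diverge, so the metric and the $\bar\partial$-operator converge to those of the direct sum. It remains to see that no curvature escapes to $D\cup Z$.

For the unmodified metrics, $k^\ep$ is $C\omega_X$-negative on $\{|\sigma|\geq2\varrho\}$. So $\pm\Theta(k^\ep)\leq dd^c\psi^\ep+C\omega_X$, where $\psi^\ep$ is defined as in Subsection \ref{adapted} from the rescaled metric and the orders of $G$. These functions converge smoothly on $X^\circ$ to the function $\psi$ of the direct sum, and they are $O(L)$. Near general points of $D$ they are bounded, because $k^\ep$ is uniformly equivalent there to its diagonal part in an adapted frame. By Lemma \ref{cutoff}, the mass of $\zeta_\ep(dd^c\psi^\ep+C\omega_X)$ converges to the mass on $X^\circ$ of $dd^c\psi+C\omega_X$, as required.

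(4) Compare the summands of $h^0$, up to factors $L^C$. For $\ell\leq0$ the metric is equivalent to $g_\alpha$, and for $\ell\geq0$ it is equivalent to $e^{-\ell F}$ in the frame $\hat v_j$. In the frame $t^{-q_a}\se_a$ we have $g_\alpha=\diag(e^{-q_a\ell})$. For small $\kappa$ the error $O(|t|^\varsigma)$ of Subsection \ref{filt} does not matter on the annulus. This proves the first claim.

On a leaf, the Laplacian of $\log\det h^0+C\log\rho+C'|z|^2$ dominates $|\Theta(h^0)|$, by (\ref{twosided}). This function is within $O(\log L)$ of one which is constant for $\ell\leq0$ and affine in $\ell$ for $\ell\geq0$. Jensen's formula gives the second claim.
\end{proof}

It follows that, in $L^1(Y)$,
\begin{equation}\label{mass}
K(h^0)=\Theta(h^0)\wedge\Omega_h-\mu\,dV_\ep+o(1),\qquad\|K(h^0)\|_{L^1}\leq C+o(1).
\end{equation}

\section{Bounding the energy}\label{energy}

For an $h^0$-Hermitian endomorphism $s$, put
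$$J(s)=\int\tr(sK(h^0))+\int\fe(s)\wedge\Omega_\ep.$$

\begin{proposition}\label{key}
Let $s=s_\ep$ satisfy $|s|\leq CL$ and $J(s)\leq0$. Then
$$\int\fd(s)\wedge\Omega_\ep\leq(C\eta+o(1))L.$$
\end{proposition}

By (\ref{mass}), the hypotheses give
\begin{equation}\label{apriori}
\int\fe(s)\wedge\Omega_h\leq CL,\qquad\int\fe(s)\wedge\Omega_v\leq C\ep L.
\end{equation}
For a constant $0<\theta<1$ we have
$$J(\theta s)\leq\theta J(s)-\tfrac12\theta(1-\theta)\int\fd(s)\wedge\Omega_\ep.$$
So the proposition follows, by letting $\theta\to0$, from
\begin{equation}\label{goal}
J(\theta s)\geq-(C\eta\theta+C'\theta^2+o(1))L.
\end{equation}
The rest of this section proves (\ref{goal}).

\subsection{Restricting to the leaves}
Let $\Omega_0$ be the pullback of $dy$ by the projection along the leaves. Let $\chi(\ell/L)$ be a cutoff equal to $1$ for $|\ell|\leq\kappa L$ and to $0$ for $|\ell|\geq2\kappa L$. Put
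$$M_y=\int_{\text{leaf through }y}\big(\tr(\chi\theta s\,\Theta(h^0))+\fe(\chi\theta s)\big).$$

\begin{lemma}\label{toleaves}
$J(\theta s)\geq\int_{\Gamma'}M_y\,dy-(C\eta\theta+C'\theta^2+o(1))L$.
\end{lemma}
\begin{proof}
We begin with the linear term. By Lemma \ref{reference}(3), its part weighted by $\zeta_\ep$ is at most $(C\eta\theta+o(1))L$ in absolute value. The rest is supported in a shrinking neighbourhood of $Y\setminus Y^\circ$.

Let $T$ be a limit of the $T_\ep$; it is a closed positive current. Its restriction to $Y\setminus Y^\circ$ is a divisor with coefficients at most $C$. So $T\wedge\Omega_h$ has mass at most $C\eta$ on $(Y\setminus Y^\circ)\setminus\Gamma'$, and we may discard everything outside the leaves.

The form $\Omega_h-\Omega_0$ restricts to zero on $\Gamma$. Near $\Gamma'$ it is therefore dominated, up to sign, by positive forms whose restriction to $\Gamma$ is arbitrarily small. Pairing these with $T$ shows that replacing $\Omega_h$ by $\Omega_0$ costs $o(L)$. By Lemma \ref{reference}(4), so does replacing $1-\zeta_\ep$ by $\chi$.

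For the energy term, let $\alpha$ be a $(1,0)$-form at a point with $z$ small and nonzero. We have
$$i\alpha\wedge\bar\alpha\wedge\Omega_h\geq(1-C\eta)\,i\alpha\wedge\bar\alpha\wedge\Omega_0-C'|z|^{2-2n}\,i\alpha\wedge\bar\alpha\wedge\Omega_v.$$
Indeed, (\ref{chart}) reduces this to the slice $x'=\text{const}$. There the lift of $\partial_z$ orthogonal to the fibres differs from $\partial_z$ by a bounded vertical vector.

On the support of $\chi$ we have $|z|^{2-2n}\leq\ep^{\kappa-1}$, so by (\ref{apriori}) the last term contributes $o(1)$. Finally,
$$\fe(\chi\theta s)\leq\fe(\theta s)+\theta^2\fd(s)+\theta^2|s|^2d\chi\wedge d^c\chi,$$
and the last two terms contribute at most $C'\theta^2L$.
\end{proof}

\subsection{Averaging on one leaf}
Let $h=h^0e^{\theta s}$. For $|\ell|\leq\kappa L$, the matrix of $h$ in the frame $\hat v_j$ is an almost periodic function of $\arg z\in\mathbb R$. Let $\gamma_y(\ell)\in\cH$ be its barycentre.

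\begin{lemma}\label{oneleaf}
For $|\ell_1|=O(\log L)$ we have, uniformly in $y$,
$$M_y\geq n\,(b_{\xi_y}+b_F)(\gamma_y(\ell_1))-o(L).$$
\end{lemma}
\begin{proof}
Smooth the corner of $\gamma^0_y$, and let $h^1$ be the metric with matrix $\gamma_y^0(\ell)$ in the frame $\hat v_j$. It is single valued, because the monodromy of this frame around $z=0$ is unitary and preserves $\xi_y$ and $F$. Its curvature has bounded mass.

By Lemma \ref{reference}(4), $h^0=h^1e^u$ with $|u|=O(\log L)$. Integrating (\ref{bochner}) for $\Phi=\frac12|\lambda|^2$ against a cutoff gives $\int_{|\ell|\leq3\kappa L}\fe(u)=o(L)$. Let $\chi_1(\ell/L)$ be $1$ for $|\ell|\leq2\kappa L$ and $0$ for $|\ell|\geq3\kappa L$. Then $h^2=h^1e^{\chi_1u}$ satisfies $M(h^1,h^2)\leq o(L)$. Putting $h'=h^2e^{\chi\theta s}$, we obtain
$$M_y=M(h^2,h')\geq M(h^1,h')-o(L).$$

Lift the rotations of $z$ to $E$ so that they fix the $\hat v_j$. The closure of this group is a compact torus, which preserves $h^1$. Let $\bar h$ be the barycentre of the translates $Rh'$ of $h'$. For each translate,
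$$M(h^1,h')=M(h^1,Rh')\geq M(h^1,\bar h)+\int\tr\big(\log(\bar h^{-1}Rh')\,\Theta(\bar h)\big).$$
The last term has mean zero, so $M(h^1,h')\geq M(h^1,\bar h)$.

The invariant metric $\bar h$ is a path in $\cH$ which extends $\gamma_y$ and agrees with $\gamma^0_y$ at both ends. For invariant metrics, Donaldson's functional and the energy of paths have the same first variation. So
$$M(h^1,\bar h)=\frac n2\int\big(|\dot\gamma_y|^2-|\dot\gamma_y^0|^2\big)\,d\ell.$$
Now use
$$\tfrac12|\dot\gamma|^2\geq-\tfrac d{d\ell}b_F(\gamma)-\tfrac12|F|^2\quad(\ell\geq\ell_1),\qquad\tfrac12|\dot\gamma|^2\geq\tfrac d{d\ell}b_{\xi_y}(\gamma)-\tfrac12|\xi_y|^2\quad(\ell\leq\ell_1).$$
For $\gamma^0_y$ these are equalities, except on an interval of length $O(\log L)$. The lemma follows.
\end{proof}

\subsection{Comparing the leaves}
We use the following theorem of Cao \cite[Theorem 0.2]{Ca}. Consider a proper map from a Kähler manifold onto a disc, with connected fibres, which is a submersion over $t\neq0$; the central fibre is arbitrary. Then the first nonzero eigenvalue of the Laplacian on the fibre over $t$ is at least $c/\log(1/|t|)$, for some $c>0$ and all small $t\neq0$. By Sard's theorem, this applies over almost every disc $x'=\text{const}$.

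Let $\ell$ range over $I=[4\log L,4\log L+1]$, so that $|t|^2\asymp\ep L^2$. Over this ring, $h^0$ is uniformly equivalent to $f^*k^\ep$ on whole fibres. Let $M_x(h)$ be Donaldson's functional on $Y_x$ from a constant metric to $h$. It does not depend on the constant metric.

By convexity, $M_x(h^0)\leq C'\int_{Y_x}|\Theta(h^0)\wedge\omega_Y^{d-1}|$. So Lemma \ref{reference}(2) and (\ref{apriori}) show that the integral of $M_x(h)$ over the ring is $O(\ep L)$. Its mean over the ring is thus $O(1/L)$.

Let $k^\flat(x)$ be the barycentre of $h$ over $Y_x$, and write $h=k^\flat e^u$. Then $u$ has mean zero and $|u|=\dist(h,k^\flat)=O(L)$. Since $(e^x-1-x)/x^2\geq1/(C(1+|x|))$, we have
$$M_x(h)=\int_{Y_x}\fe(u)\wedge\omega_Y^{d-1}\geq\frac1{C'L}\int_{Y_x}|\nabla u|^2.$$
Cao's theorem gives $\int_{Y_x}|u/L|^2\leq C(x')M_x(h)$. By dominated convergence, $\dist(h,k^\flat)/L$ tends to $0$ in mean over the ring and the fibres.

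Let $\bar k(x',\ell)\in\cH$ be the barycentre of $k^\flat$ over $\arg t\in\mathbb R$, in the frame $\hat v_j$. By Subsection \ref{sym}, $\dist(\gamma_y(\ell),\bar k(x',\ell))$ is $o(L)$ in mean over $\Gamma'\times I$. Moreover,
$$\dist(\bar k,1)\leq C\theta L+o(L).$$
The product $\bar k$ is invariant under the monodromy around $t=0$, so the grading of $H_{x'}$ is orthogonal for it.

On the totally geodesic space of such products, consider the convex function
$$\Psi_{x'}=\int_{\Gamma'\cap Y_{x'}}(b_{\xi_y}+b_F)\,d\nu_{x'}(y).$$
Let $\eta(x')=1-\nu_{x'}(\Gamma')$, so that $\int_D\eta(x')\,\omega_X^{m-1}\leq C\eta$. By (\ref{slope}) and condition (b), the slopes at infinity of $\Psi_{x'}$ along unit speed rays are at least $-C\eta(x')$. Convexity and the compactness of the unit sphere then give, for almost every $x'$,
$$\Psi_{x'}(\bar k)\geq-C\eta(x')\theta L-o(L).$$

The measure $n\,dy$ is the integral of the $\nu_{x'}$ against $\omega_X^{m-1}$. Averaging Lemma \ref{oneleaf} over $\ell_1\in I$ and using dominated convergence, we obtain
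$$\int_{\Gamma'}M_y\,dy\geq-(C\eta\theta+o(1))L.$$
Together with Lemma \ref{toleaves}, this proves (\ref{goal}) and Proposition \ref{key}. \qed

\section{Proof of Theorem \ref{main}}\label{proof}

Write $h_\ep=h^0e^s$, and let $\bar\lambda_a$ be a median of the eigenvalue $\lambda_a$ on $Y$. We do not assume any bound on $s$. For a Lipschitz function $\zeta$, formula (\ref{bochner}) gives
\begin{equation}\label{test}
\int\zeta\,Q_\Phi\wedge\Omega_\ep=-\int\zeta\tr(\Phi'(s)K(h^0))-\int d\zeta\wedge d^c\Phi(\lambda)\wedge\Omega_\ep.
\end{equation}
Transport the connection of $h_\ep$ by the isometry $e^{s/2}$, and let $\mathsf a$ be its difference with the connection of $h^0$. The $(0,1)$-part of $\mathsf a$ is $-(\bar\partial e^{s/2})e^{-s/2}$. So $|\mathsf a|^2$ is bounded by a constant times the trace of
\begin{equation}\label{diff}
\fd(s)+\sum\min(1,|x_{ab}|)\,|e^{x_{ab}}-1|\,\beta_{ab}.
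\end{equation}
On compact subsets of $Y^\circ$, the forms $\Omega_\ep$ are bounded below by a fixed positive form.

\subsection{A uniform bound}
If $\Phi$ is convex with bounded gradient, then (\ref{test}) with $\zeta=1$ and (\ref{mass}) give $\int Q_\Phi\wedge\Omega_\ep\leq C$. Taking $\Phi=\sum_j\log\tr\Lambda^je^s$, we see that the sum in (\ref{diff}) is bounded in $L^1_{\rm loc}$.

Next take $\Phi=\sum\phi(\lambda_a)$, where $\phi''$ is a bump function around a unit interval. This bounds $\int|\nabla\lambda_a|^2$ on the set where $\lambda_a$ lies in that interval, uniformly in the interval. By the lemma of Boccardo and Gallou\"et \cite{BG}, $\nabla\lambda_a$ is then bounded in $L^p_{\rm loc}$ for some $p>1$. Hence
\begin{equation}\label{Lp}
\mathsf a\text{ is bounded in }L^p_{\rm loc}(Y^\circ),\text{ independently of }\eta.
\end{equation}

\subsection{Removing the singular fibres}
Choose a smooth function $\phi$ with $0\leq\phi'\leq1$ and $|\phi|\leq CL$, such that $\phi'=1$ within distance $L$ of every $\bar\lambda_a$. Apply (\ref{test}) with $\zeta=1$ and $\Phi'(s)=\phi(s)$. We have $\frac12\phi'^2\leq\phi'$, and $e^y-1-y\leq y(e^x-1)$ for $y$ between $0$ and $x$. So $\fe(\phi(s))\leq Q_\Phi$, and $J(\phi(s))\leq0$. Proposition \ref{key} gives
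\begin{equation}\label{trunc}
\sum_a\int_{|\lambda_a-\bar\lambda_a|\leq L}d\lambda_a\wedge d^c\lambda_a\wedge\Omega_\ep\leq(C\eta+o(1))L.
\end{equation}

Now apply (\ref{test}) with
$$\Phi=\sum_{a,b}\log\cosh(\lambda_a-\bar\lambda_b),\qquad\zeta=\zeta_\ep\zeta',\qquad\zeta'=\prod_a\big(1-|\lambda_a-\bar\lambda_a|/L\big)_+.$$
Since $d\zeta_\ep\wedge\Omega_v=0$, the bounds (\ref{cut}) and (\ref{trunc}) give $\int d\zeta\wedge d^c\zeta\wedge\Omega_\ep\leq C/L$. Using Lemma \ref{reference}(3), the Cauchy--Schwarz inequality and (\ref{trunc}) again, we obtain
\begin{equation}\label{small}
\int\zeta_\ep\zeta'\,Q_\Phi\wedge\Omega_\ep\leq C\sqrt\eta+o(1).
\end{equation}

\subsection{Proof of (2)}
Let $\eta=\eta(\ep)$ tend to $0$ so slowly that the $o(1)$ terms above still tend to $0$. By Lemma \ref{reference}(3) and Proposition \ref{HE}, we can also arrange that the connections of $h^0$ converge to that of $f^*k_\infty$, and that $K(h^0)\to0$ locally uniformly on $Y^\circ$. It remains to show that $\mathsf a\to0$ in $L^1_{\rm loc}$.

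Let $[\,\cdot\,]$ denote truncation to $[-1,1]$. By (\ref{trunc}), the functions $[(\lambda_a-\bar\lambda_a)/L]$ have gradient tending to $0$ in $L^2_{\rm loc}$. They have median $0$, and $Y^\circ$ is connected and of full measure. So they tend to $0$ in measure, and $\zeta'\to1$ in measure.

By (\ref{trunc}) and (\ref{small}), the same argument applies to $\zeta'[\lambda_a-\bar\lambda_a]$. Thus $\lambda_a-\bar\lambda_a\to0$ in measure.

Where all $|\lambda_a-\bar\lambda_a|\leq1$, the form (\ref{diff}) is at most $CQ_\Phi$. So (\ref{small}) implies that $\mathsf a\to0$ in measure. By (\ref{Lp}), it tends to $0$ in $L^1_{\rm loc}$.

\subsection{Proof of (3)}
When $N=1$, constant multiples of $h^0$ converge locally uniformly to $f^*k_\infty$. The bounded endomorphisms $\tanh(s-\bar\lambda_r)$ have covariant derivative at most $C|\mathsf a|$. Any limit of them is therefore parallel, and so is scalar by Proposition \ref{HE}. Hence $\bar\lambda_1-\bar\lambda_r\to0$.

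The functions $u=\lambda_1-\bar\lambda_1$ and $u=\bar\lambda_r-\lambda_r$ tend to $0$ in $L^1_{\rm loc}$, and satisfy $dd^cu\wedge\Omega_\ep\geq-|K(h^0)|$. Moser's iteration on the preimage of a ball in $X^\circ$ is uniform in $\ep$, because $\Omega_\ep$ is bounded below and cutoffs pulled back from $X$ have bounded gradient. So $u_+\to0$ locally uniformly, which means that $s-\bar\lambda_1\to0$ locally uniformly. \qed

\section{Examples}\label{ex}

\subsection{All parabolic sheaves occur}

\begin{corollary}\label{every}
Let $(V,P)$ be a stable parabolic sheaf along a nonempty reduced divisor $D\subset X$. There are a fibration $f:Y\to X$, a Kähler form $\omega_Y$ and a vector bundle $E$, stable for all small $\ep$, whose suitably scaled Hermite--Einstein metrics converge to $f^*k_\infty$ locally uniformly on $Y^\circ$.
\end{corollary}
\begin{proof}
Let $\Lambda_{i0},\Lambda_{i1},\dots$ be the lattices $P_i^{-a}$, for $a\in[0,1)$, which occur on intervals of positive length, and let $\nu_{ij}$ be these lengths. Take the product of $X$ with one $\PP^1$ for each $D_i$, with coordinate $w_i$. Choose distinct points $w_{ij}$, $j\geq1$. Let $Y_0$ be the closure of the graph of the meromorphic maps $[\sigma_i:w_i-w_{ij}]$ to $\PP(\cO(D_i)\oplus\cO)$.

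Give area $\nu_{i0}$ to the $i$-th $\PP^1$, and area $\nu_{ij}$ to the fibres of the $(i,j)$-th projective bundle. The fibre of $Y_0$ over a general point of $D_i$ is then reduced, with components $\Gamma_{ij}$ of relative volumes $\nu_{ij}$.

Let $E$ agree with $f^*V$ off $D$ and with $f^*\Lambda_{ij}$ along $\Gamma_{ij}$. Over general points of $D$ it is locally a sum of line bundles. Blowing up over a subset of codimension $2$ in $X$, we make the total space smooth and Kähler and $E$ locally free, without changing these volumes.

A vector of order $p$ has order $\lfloor a+p\rfloor$ for the lattice $P^{-a}_i$, and $\int_0^1\lfloor a+p\rfloor\,da=p$. It follows that $\deg_E=\deg_P$, and that $W_x=0$ for $F=0$. So $(P,0)$ is balanced, and Lemma \ref{stab} and Theorem \ref{main}(3) apply.
\end{proof}

For a smooth divisor and two lattices, $Y_0$ is the manifold $X_D$ of \cite{M}, and $E$ is one of the equivariant bundles considered there.

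\subsection{The case $\dim X=1$}\label{curve}
Here $k_\infty$ is projectively flat. Let $X$ have positive genus, let $D$ be a point, and let $Y=X_D$ be the blow up of $X\times\PP^1$ at a point over $D$. Give volume $\frac12$ to both components $\Gamma_1,\Gamma_2$ of the singular fibre.

Let $V$ have rank $2$ and degree $1$, and let $v_1,v_2$ be a frame near $D$. Define $E$ to be $f^*V$ off the singular fibre, and
$$\cO(\Gamma_1-\Gamma_2)\,v_1\oplus\cO(\Gamma_2-\Gamma_1)\,v_2$$
near it. This bundle is $\mathbb C^\times$-equivariant, but its weights at the node differ by $2$, so it is excluded in \cite{M}. We have $\mu=\frac12$ and $\delta=1$.

Let $P$ be the trivial parabolic structure on $V$. Along $\Gamma_i$, the filtration $\xi$ has weight $1$ on $v_i$ and weight $-1$ on the quotient. So $P$ is the barycentre. For a line subbundle $S$ we have $\deg_ES=\deg S$ if its fibre at $D$ is spanned by $v_1$ or $v_2$, and $\deg_ES=\deg S-1$ otherwise.

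If $V$ is stable, then $E$ is stable for small $\ep$ and $(P,0)$ is balanced. The limit connection extends smoothly across $D$.

Now let $V=S\oplus\cO$, where $\deg S=1$ and the fibre of $S$ at $D$ contains neither $v_1$ nor $v_2$. Every line subbundle has $\deg_E\leq0$, so $E$ is again stable for small $\ep$, but the barycentre is unstable. Give weight $\frac12$ to $S$ and $-\frac12$ to $V/S$. Condition (a) holds. Condition (b) holds because the three lines at $D$ are distinct and carry equal weights. So the limit is the sum of $S$, with order $-\frac12$ at $D$, and $\cO$, with order $\frac12$.

The two stable bundles have the same Chern classes and are isomorphic near the singular fibre. Yet the first limit is irreducible, with local holonomy $1$ around $D$, and the second is reducible, with local holonomy $-1$.

\end{document}
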